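\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Entire solutions of parabolic equations on the real line:\\
a general classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the bounded entire solutions of the semilinear parabolic equation
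$u_t=u_{xx}+f(u)$ on the real line. The function $f$ is locally Lipschitz, and
nothing is assumed about the sign of the solutions, their oscillations, or their
behavior at infinity. Any $n$ values of an entire solution are interpolated by a
unique upper and a unique lower extremal entire solution, and at a further point
every value between these two is attained. Iteration gives a parametrization of
all entire solutions by free parameters in $[-1,1]$, analogous to Schur's
parametrization of bounded holomorphic functions. For nondegenerate multistable
$f$, the extremal solutions originate at $t=-\infty$ from finitely many traveling
fronts and ground states, so every bounded entire solution is a locally uniform
limit of such superpositions. For smooth bistable $f$, balanced or not, we list
all the superpositions: they correspond bijectively to a sign and an arbitrary
finite configuration of zeros and collision points. In the bistable case, the set
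of all bounded entire solutions is a Hilbert cube.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction and main results}

\subsection{Background}
Consider the equation
\begin{equation}\label{eq}
  u_t=u_{xx}+f(u),\qquad x\in\R,
\end{equation}
with a locally Lipschitz function $f$. A solution defined for all $t\in\R$ is
called \emph{entire}. If $u$ is a bounded solution for $t>0$, $t_k\to\infty$, and
$y_k\in\R$, then a subsequence of $u(\cdot+y_k,\cdot+t_k)$ converges locally
uniformly to a bounded entire solution. Thus the entire solutions account for
everything that can be observed in bounded regions at large times.

This is the route by which Pauthier and Pol\'a\v{c}ik \cite{PP2,PP3}, continuing
\cite{PP1}, proved their quasiconvergence theorems for initial data with limits
at $\pm\infty$. They showed that certain entire solutions, which have spatial
limits and whose trajectories in the phase plane stay in one annulus of periodic
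orbits, connect two sets of steady states. They also pointed out
\cite[Section 1.1]{PP2} that nothing like a general classification of the entire
solutions of \eqref{eq} was available, in contrast to the situation on bounded
intervals \cite{BF,FR}. The aim of this paper is to give such a classification.

Many particular families are known. For bistable $f$, entire solutions describing
the annihilation of two fronts were constructed and characterized in
\cite{Ya,CG,CGN}. Solutions with merging fronts were found in \cite{MN,CGNY}, a
solution with two colliding pulses in \cite{MP}, and solutions of the Allen--Cahn
equation with any number of layers in \cite{dPG}. Entire solutions that are
uniformly localized in the past are described in \cite{HNi}. The most complete
results concern solutions lying between the two zeros of a concave
Fisher--KPP nonlinearity. Hamel and Nadirashvili \cite{HN1,HN2} constructed an
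infinite-dimensional family of them and conjectured that its closure contains all
such solutions. Guo, Wang, and Zhou \cite{GWZ} have recently proved this
conjecture, in all dimensions: each such solution is a limit of solutions
generated by finitely many fronts and, possibly, a spatially constant solution.
That theory concerns solutions which stay on one side of an unstable zero. Here
the solutions may cross the zeros of $f$, and may do so infinitely many times.

We prove three kinds of results. Theorems \ref{thm:1} and \ref{thm:2} parametrize
all bounded entire solutions, for any $f$, by means of a distinguished class of
extremal solutions. Theorem \ref{thm:3} shows that, for nondegenerate multistable
$f$, the extremal solutions are superpositions of finitely many traveling waves.
This gives a counterpart of the Hamel--Nadirashvili conjecture for all such
equations on the line. Theorems \ref{thm:4} and \ref{thm:5} determine all the
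superpositions when $f$ is bistable.

\subsection{Standing hypotheses and notation}
Our standing hypothesis is
\begin{description}
\item[(F)] $f$ is Lipschitz on $[-1,1]$ and $f(-1)=f(1)=0$.
\end{description}
We denote by $\cE$ the set of entire solutions with values in $[-1,1]$. With the
topology of locally uniform convergence on $\R^2$, it is a compact metrizable
space. Any bounded entire solution of any equation \eqref{eq} fits in this setting
after a modification of $f$ outside its range and an affine change of $u$. If
$uf(u)<0$ for $|u|>1$, then $\cE$ is the set of all bounded entire solutions.

In some results we assume, in addition, one of the following conditions.
\begin{description}
\item[(ND)] $f\in C^1[-1,1]$, $f'\neq0$ at each zero of $f$, and $f'(\pm1)<0$.
\item[(B)] (ND) holds and $f$ has exactly one zero $\theta$ in $(-1,1)$.
\end{description}
A zero of $f$ is \emph{stable} if $f'<0$ there, and \emph{unstable} if $f'>0$. We
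set $F(s):=\int_0^sf$.

Let $z(g)$ denote the number of zeros of a function $g$ on $\R$. The \emph{order}
of $U\in\cE$ is
\[
  \ord U:=\sup\{z(U(\cdot,t)-V(\cdot,t)):\ V\in\cE\setminus\{U\},\ t\in\R\}
  \in\N_0\cup\{\infty\}.
\]
We also need a signed version of this notion. For $n\ge0$, let $\Sigma_n^\pm$ be
the set of step functions
\[
  \sigma(x)=\pm\prod_{j=1}^n\sgn(x-\xi_j),\qquad
  -\infty\le\xi_1\le\dots\le\xi_n\le\infty,
\]
where functions equal almost everywhere are identified, and let
$\Sigma_n:=\Sigma_n^+\cup\Sigma_n^-$. Define
\[
  \cC_n^\pm:=\{g\in L^\infty(\R):\ \sigma g\ge0\text{ a.e. for some }
  \sigma\in\Sigma_n^\pm\}.
\]
Thus $g\in\cC_n^+$ means that $g$ has at most $n$ sign changes and that, if it has
exactly $n$, its last sign is positive. For $n\ge1$,
\begin{equation}\label{both}
  g\in\cC_n^+\cap\cC_n^-\iff g\text{ has at most $n-1$ sign changes.}
\end{equation}
The \emph{extremal solutions} are the elements of the sets
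\[
  \cB_n^\pm:=\{U\in\cE:\ U(\cdot,t)-V(\cdot,t)\in\cC_n^\pm
  \text{ for all }V\in\cE,\ t\in\R\}.
\]
These sets are compact and invariant under translations in $x$ and $t$. Their
elements have order at most $n$ (Lemma \ref{le:cones}). Clearly,
$\cB_0^\pm=\{\pm1\}$.

\subsection{Classification theorems}
The first theorem solves the interpolation problem in $\cE$.

\begin{theorem}\label{thm:1}
Let $V\in\cE$, let $n\ge0$, and let $x_0,\dots,x_n$ be distinct points. Set
\[
  \cE_n(V):=\{W\in\cE:\ W(x_j,0)=V(x_j,0)\text{ for all }j<n\}.
\]
\begin{itemize}
\item[(i)] $\cE_n(V)$ contains exactly one element $U_n^+$ of $\cB_n^+$ and
exactly one element $U_n^-$ of $\cB_n^-$.
\item[(ii)] The set $\{W(x_n,0):W\in\cE_n(V)\}$ is the closed interval with
endpoints $U_n^\pm(x_n,0)$. The value $U_n^\pm(x_n,0)$ is taken only by
$W=U_n^\pm$.
\item[(iii)] This interval reduces to a point if and only if $\ord V<n$.
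\end{itemize}
\end{theorem}

Now fix a bounded sequence of distinct points $x_0,x_1,\dots$. The solutions
$U_n^\pm$ depend only on the values $V(x_j,0)$ with $j<n$. We can therefore
prescribe the values of a solution one after another, by
\begin{equation}\label{schur}
  V(x_n,0)=\frac{1+\gamma_n}2\,U_n^+(x_n,0)+\frac{1-\gamma_n}2\,U_n^-(x_n,0),
  \qquad n=0,1,\dots
\end{equation}

\begin{theorem}\label{thm:2}
For each $\gamma\in[-1,1]^{\N_0}$ there is exactly one $V=\Gamma(\gamma)\in\cE$
satisfying \eqref{schur}. The map $\Gamma:[-1,1]^{\N_0}\to\cE$ is continuous and
onto, and
\[
  \Gamma(\gamma')=\Gamma(\gamma)\iff
  \gamma_n'=\gamma_n\ \text{ for all }n\le\ord\Gamma(\gamma).
\]
Moreover, $U_n^\pm\to V$ in $\cE$ as $n\to\infty$, uniformly with respect to
$V\in\cE$.
\end{theorem}

So the solutions of finite order are described by finitely many parameters, and
they are dense in $\cE$. We next say what they look like. Assume (ND). By a
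\emph{wave} we mean a solution $\phi(x-ct)$ of one of two types:
\begin{itemize}
\item a \emph{front}: $\phi'\ne0$ everywhere and $\phi(\pm\infty)$ are stable
zeros ($c=0$ is allowed);
\item a \emph{ground state}: $c=0$, $\phi$ is nonconstant, and
$\phi(-\infty)=\phi(\infty)$ is a stable zero.
\end{itemize}
Let $\phi_1,\dots,\phi_k$, $k\ge0$, be waves with speeds $c_i$ and limits
$\phi_i(-\infty)=b_{i-1}$, $\phi_i(\infty)=b_i$ (if $k=0$, then $b_0$ is any
stable zero). We say that $U$ \emph{originates from these waves} if there are
$C^1$ functions $a_i(t)$ such that, as $t\to-\infty$,
\begin{equation}\label{orig}
\begin{gathered}
  a_i'(t)\to c_i,\qquad a_{i+1}(t)-a_i(t)\to\infty,\\
  \sup_{x\in\R}\Big|U(x,t)-b_0-\sum_{i=1}^k
  \big(\phi_i(x-a_i(t))-b_{i-1}\big)\Big|\to0 .
\end{gathered}
\end{equation}
Note that this forces $c_1\ge\dots\ge c_k$.

\begin{theorem}\label{thm:3}
Assume {\rm(ND)}. Every $U\in\cE$ of finite order originates from finitely many
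waves. Consequently, every $V\in\cE$ is a locally uniform limit of entire
solutions originating from finitely many waves.
\end{theorem}

In the bistable case the converse holds as well, and the order can be read from
the parameters.

\begin{theorem}\label{thm:4}
Assume {\rm(B)}.
\begin{itemize}
\item[(i)] For $U\in\cE$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $U$ has finite order;
\item[(b)] $U$ originates from finitely many waves;
\item[(c)] for each $\e>0$, the measure of $\{x:|U(x,t)|\le1-\e\}$ stays bounded
as $t\to-\infty$.
\end{itemize}
If they hold, then $\ord U=n:=\lim_{t\to-\infty}z(U(\cdot,t)-\theta)$, the limit
$U(\infty,t)=\pm1$ is independent of $t$, and $U\in\cB_n^\pm$ with the same sign.
\item[(ii)] $\ord\Gamma(\gamma)$ is the first index $n$ with $|\gamma_n|=1$, and
it is infinite if there is no such index. Thus the solutions of infinite order
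correspond bijectively to $(-1,1)^{\N_0}$, and those of order $n$ form two cells,
each homeomorphic to $\R^n$.
\item[(iii)] $\cE$ is homeomorphic to the Hilbert cube.
\end{itemize}
\end{theorem}

The cells have geometric coordinates. Assume (B) and $f\in C^\infty$. For
$U\in\cE\setminus\{\theta\}$, let $\mu(x,t)\in\N_0$ be the order of vanishing of
$U(\cdot,t)-\theta$ at $x$. Set
\[
  D_U(x,0):=\mu(x,0),\qquad D_U(x,t):=2\lfloor\mu(x,t)/2\rfloor\quad(t<0).
\]
The function $D_U$ records the zeros of $U-\theta$ at time $0$, and the places
where zeros have collided and disappeared before time $0$. By a
\emph{configuration} we mean any function $D:\R\times(-\infty,0]\to\N_0$ with
finite support which takes even values for $t<0$. Its degree $\deg D$ is the sum
of its values.

\begin{theorem}\label{thm:5}
Assume {\rm(B)} and $f\in C^\infty$. The map $U\mapsto(D_U,U(\infty,0))$ is a
bijection from the set of solutions of finite order onto the set of all pairs
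$(D,\pm1)$, where $D$ is a configuration. Moreover, $\ord U=\deg D_U$.
\end{theorem}

\begin{remark}
(i) If $F(1)=F(-1)$, a solution of order $n$ originates from $n$ standing fronts.
If $F(1)>F(-1)$, the ordering of the speeds shows that it originates from a row of
ground states, preceded by a decreasing front if $U(-\infty,t)=1$ and followed by
an increasing front if $U(\infty,t)=1$. All these patterns occur. For example, the
entire solutions originating from $k$ pulses form one cell of dimension $2k$. The
solutions in \cite{Ya,CG,CGN} that consist of two bistable fronts have order $2$,
the solution of \cite{MP} has order $4$, and the $n$-layer solutions of \cite{dPG}
have order $n$. Theorem \ref{thm:5} imposes no separation condition on the zeros
or the collisions.

(ii) For any $f$, the equality $|\gamma_n|=1$ implies $\ord\Gamma(\gamma)\le n$.
Without (B), the order can also be finite when all $|\gamma_n|<1$. For instance,
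if $f\equiv0$, all elements of $\cE$ are constants and have order $0$. For general
$f$, we do not determine explicitly at which parameters this happens.
\end{remark}

Theorem \ref{thm:2} has the following consequence for the Cauchy problem. No
condition on the behavior of the initial data at infinity is needed.

\begin{corollary}\label{cor}
Given $\e,R>0$, there are $n$ and $T$ with the following property. If $u$ is any
solution of \eqref{eq} for $t>0$ with values in $[-1,1]$, $y\in\R$, and $s\ge T$,
then for some $U\in\cB_n^+$
\[
  |u(y+x,s+t)-U(x,t)|<\e\qquad(|x|,|t|\le R).
\]
\end{corollary}

\subsection{Step functions and extremal solutions}
The starting observation is that if $\sigma\in\Sigma_n^\pm$ and $|g|\le1$, then
$\sigma-g\in\cC_n^\pm$, however wildly $g$ oscillates. This relation is preserved
by the equation. For $n=1$, it is the steepness argument of Kolmogorov,Petrovskii, and Piskunov \cite{KPP}, which was used in \cite{DGM,Na} to construct
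terraces and critical fronts. We use it for all $n$, start the solutions at a time
$r\to-\infty$, and find the positions of the jumps by invariance of domain.

The resulting picture has classical linear models, from which we have borrowed
freely. They are the principal representations in the Markov moment problem
\cite{KN}, Karlin's perfect splines \cite{Ka}, and Schur's algorithm \cite{Sc}.
The solutions of finite order play the role of finite Blaschke products. Theorem
\ref{thm:5} is reminiscent of Taubes' classification of vortices by their zeros
\cite{Ta}.

The proof of Theorem \ref{thm:3} uses spatial trajectories, as in \cite{Po,PP2},
and the zeros of linear combinations of $U_t$ and $U_x$, a device familiar from
equations on the circle \cite{AF}. The main point in Theorem \ref{thm:4} is that
any superposition of waves can be shadowed by solutions with step initial data.

Section \ref{sec:pre} contains preliminary material. Theorems \ref{thm:1} and
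\ref{thm:2} and Corollary \ref{cor} are proved in Section \ref{sec:int}, Theorem
\ref{thm:3} in Section \ref{sec:res}, and Theorems \ref{thm:4} and \ref{thm:5} in
Section \ref{sec:bi}.

\section{Preliminaries}\label{sec:pre}

\subsection{Zero number and sign patterns}
The difference of two solutions of \eqref{eq} solves a linear equation
\begin{equation}\label{lin}
  w_t=w_{xx}+q(x,t)w,\qquad x\in\R,\ t>r,
\end{equation}
with $q\in L^\infty$. So does $\alpha u_t+\beta u_x$ for a solution $u$. All
solutions of \eqref{lin} considered below are bounded on bounded time intervals.
We write $z_I$ for the number of zeros in an interval $I$. The following lemma is
due to \cite{An,Ch}.

\begin{lemma}\label{le:zero}
Let $w\not\equiv0$ solve \eqref{lin}. For each $t>r$, the zeros of $w(\cdot,t)$
are isolated and of finite order. Let $r<t_1<t_2$, and let $I$ be either $\R$ or a
bounded open interval with $w\ne0$ on $\partial I\times[t_1,t_2]$. Then
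$z_I(w(\cdot,t_1))\ge z_I(w(\cdot,t_2))$. The inequality is strict if the
right-hand side is finite and $w(\cdot,t_2)$ has a multiple zero in $I$.
\end{lemma}

\begin{lemma}\label{le:cones}
Let $w\not\equiv0$ solve \eqref{lin} with initial value
$w(\cdot,r)\in\cC_n^\pm$, and let $t>r$. Then $w(\cdot,t)\in\cC_n^\pm$ and
$z(w(\cdot,t))\le n$. If $w(\cdot,t)$ vanishes at $n$ distinct points $x_j$, then
\begin{equation}\label{sign}
  \sgn w(x,t)=\pm\prod_j\sgn(x-x_j)\qquad(x\in\R).
\end{equation}
\end{lemma}

\begin{proof}
A continuous function $g$ fails to belong to $\cC_n^\pm$ if and only if there are
points $y_0>\dots>y_n$ with $\pm(-1)^jg(y_j)<0$. Suppose that $w(\cdot,r)$ is
continuous and that $w(\cdot,t)$ has such points. By the maximum principle, each
$(y_j,t)$ can be joined to the line $\R\times\{r\}$ by a curve in $\R\times[r,t]$
on which $w\neq0$. Consecutive curves are disjoint, so their endpoints lie in the
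same order. Hence $w(\cdot,r)\notin\cC_n^\pm$, a contradiction. Discontinuous
initial values are handled by approximation, since $\Sigma_n^\pm$ is compact in
$L^1_{loc}$ and so $\cC_n^\pm$ is closed under bounded a.e.\ convergence.

Let $I$ be a bounded interval with $w(\cdot,t)\ne0$ on $\partial I$. By Lemma
\ref{le:zero}, there are times $t'<t$ arbitrarily close to $t$ at which all zeros
in $I$ are simple, so that $z_I(w(\cdot,t'))\le n$. Therefore
$z_I(w(\cdot,t))\le n$, with equality only if all these zeros are simple. The
remaining statements follow.
\end{proof}

\begin{lemma}\label{le:limit}
Let $w$ be a bounded solution of \eqref{lin} on $\R^2$ with at most $n$ sign
changes at each time. Let $\tilde w$ be a locally uniform limit of
$w(\cdot+y_k,\cdot+t_k)$ with $t_k\to-\infty$. Then $\tilde w$ has at most $n$
sign changes at each time, and either $\tilde w\equiv0$ or $\tilde w(\cdot,t)$ has
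only simple zeros for all $t$.
\end{lemma}

\begin{proof}
This argument is standard, cf.\ \cite[Lemma 2.6]{DM}. The $x$-derivatives converge
too, and $\tilde w$ solves an equation of the form \eqref{lin}. Suppose that
$\tilde w\not\equiv0$ has a multiple zero. Enclose it in a rectangle such that
$\tilde w$ has no zeros on the lateral sides and only simple zeros on the top and
bottom. There are fewer zeros on the top than on the bottom. The same is then true
of $w(\cdot+y_k,\cdot+t_k)$ for large $k$, so this function has a multiple zero in
the rectangle. But $z(w(\cdot,t))\le n$ can drop only finitely many times.
\end{proof}

\subsection{Waves and their linearizations}\label{sec:waves}
Assume (ND). The profile of any solution $\phi(x-ct)$ satisfies
\begin{equation}\label{H}
  \phi''+c\phi'+f(\phi)=0,\qquad
  \big(\tfrac12\phi'^2+F(\phi)\big)'=-c\,\phi'^2 .
\end{equation}
We use the following theorem of Fife and McLeod \cite[Theorem 3.1]{FM}.

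\begin{theorem}\label{thm:FM}
Let $\phi$ be an increasing front with speed $c$ and limits $a<b$. If a solution
$u$ takes values in $[a,b]$, and $u(-\infty,0)=a$, $u(\infty,0)=b$, then
$u(\cdot+ct,t)$ converges uniformly to a translate of $\phi$ as $t\to\infty$.
\end{theorem}

In particular, a front is determined by its limits, up to translation. Each stable
zero is the limit of at most two ground states, up to translation. So there are
only finitely many waves modulo translations.

Now assume (B), and let $\phi$ be a wave with speed $c$, or one of the constants
$\pm1$ (with $c=0$). Put $m(\phi):=z(\phi-\theta)$. This number is $0$ for the
constants, $1$ for a front, and $2$ for a ground state. Consider
$L_\phi=\partial_x^2+c\partial_x+f'(\phi)$ in the space of bounded uniformly
continuous functions. It is well known \cite[Section 5.4]{He} that, for some
$\delta>0$, the spectrum of $L_\phi$ in $\{\operatorname{Re}\lambda\ge-2\delta\}$
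consists of $m(\phi)$ simple eigenvalues. They are $0$, with eigenfunction $\phi'$,
if $\phi$ is a wave, and in addition one eigenvalue $\lambda>0$, with a positive
exponentially decaying eigenfunction $\chi$, if $\phi$ is a ground state. On the
complementary invariant subspace, $\|e^{tL_\phi}\|\le Ce^{-2\delta t}$. We fix one
$\delta$ for all $\phi$.

\subsection{Compactness and limit sets}
Let $K:=\{g\in L^\infty(\R):|g|\le1\}$, with the topology of $L^1_{loc}$. Given an
initial time $r$, let $u^g$ be the solution of \eqref{eq} with $u^g(\cdot,r)=g$.
If $\Lambda$ is the Lipschitz constant of $f$, then
\begin{equation}\label{dep}
  |u^g-u^h|(\cdot,t)\le e^{\Lambda(t-r)}e^{(t-r)\partial_x^2}|g-h|.
\end{equation}
Hence $g\mapsto u^g$ is continuous for locally uniform convergence in $\{t>r\}$.
By parabolic estimates, any sequence of solutions with values in $[-1,1]$ and
initial times tending to $-\infty$ has a subsequence converging to an element of
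$\cE$. The derivatives $u_x,u_t,u_{xx},u_{xt}$ are uniformly bounded on $\cE$ and
converge locally uniformly along such subsequences. Since $\sigma-g\in\cC_n^\pm$
for $\sigma\in\Sigma_n^\pm$ and $g\in K$, Lemma \ref{le:cones} gives the following
fact.

\begin{lemma}\label{le:steps}
A locally uniform limit of solutions with initial values in $\Sigma_n^\pm$ and
initial times tending to $-\infty$ belongs to $\cB_n^\pm$.
\end{lemma}

For $U\in\cE$, let $A(U)\subset\cE$ be the set of all limits of
$U(\cdot+y_k,\cdot+t_k)$ with $y_k\in\R$ and $t_k\to-\infty$. It is compact and
invariant under translations in $x$ and $t$. The \emph{spatial trajectory} of
$g\in C^1(\R)$ is the curve $\tau(g):=\{(g(x),g'(x)):x\in\R\}$.

\section{Interpolation by extremal solutions}\label{sec:int}

Only (F) is assumed in this section. With Theorem \ref{thm:5} in mind, we allow
more general data than point values. An \emph{observation of degree $n\ge1$} is a
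map $P$ which assigns to a solution $n$ numbers and has the property (P) below.
Each of these numbers is the value of the solution at a prescribed point of the
$(x,t)$-plane or, if $f\in C^\infty$, the value of one of its $x$-derivatives.
\begin{description}
\item[(P)] If $u\not\equiv v$ are solutions with $Pu=Pv$, then $u-v$ has at least
$n$ sign changes at every time preceding all the prescribed points.
\end{description}
By Lemma \ref{le:cones}, evaluation at $n$ distinct points at one time is an
observation of degree $n$.

\subsection{Solutions with step initial data}
Fix an initial time $r$ preceding the prescribed points, and write $Pg:=Pu^g$.
This defines a continuous map $P:K\to\R^n$.

\begin{lemma}\label{le:finite}
Let $P$ be an observation of degree $n$.
\begin{itemize}
\item[(i)] If $\sigma\in\Sigma_{n-1}$, $g\in K$, and $Pg=P\sigma$, then $g=\sigma$.
\item[(ii)] $P$ maps each of the sets $\Sigma_n^+$, $\Sigma_n^-$ homeomorphically
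onto $P(K)$.
\item[(iii)] The set $O:=P(K\setminus\Sigma_{n-1})$ is open and connected.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the function $u^\sigma-u^g$ has at most $n-1$ sign changes, so it vanishes
identically by (P). If $\sigma,\sigma'\in\Sigma_n^+$, then both
$u^\sigma-u^{\sigma'}$ and its negative belong to $\cC_n^+$ at all times. By
\eqref{both} and (P), the map $P$ is injective on $\Sigma_n^+$.

The elements of $\Sigma_{n-1}$ are extreme points of the convex set $K$. Hence
$K\setminus\Sigma_{n-1}$ is convex, and $O$ is connected. The set
$\Sigma_n^+\setminus\Sigma_{n-1}$ is parametrized, continuously and injectively,
by the open set $\{\xi_1<\dots<\xi_n\}\subset\R^n$. By invariance of domain, its
image $O^+\subset O$ is open. By (i), $O^+=O\cap P(\Sigma_n^+)$, and this set is
closed in $O$ because $\Sigma_n^+$ is compact. Therefore $O^+=O$. Since
$\Sigma_{n-1}\subset\Sigma_n^+$, we obtain $P(\Sigma_n^+)=P(K)$. The same
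arguments apply to $\Sigma_n^-$.
\end{proof}

\begin{lemma}\label{le:slice}
Let $r<0$, let $x_0,\dots,x_n$ be distinct, and set
$P_ng:=(u^g(x_j,0))_{j<n}$. For each $y\in P_n(K)$, the set
$\{u^g(x_n,0):g\in K,\ P_ng=y\}$ is an interval.
\end{lemma}

\begin{proof}
For $n=0$, this follows from the connectedness of $K$. Let $n\ge1$, and let $O_n$
and $O_{n+1}$ be the sets in Lemma \ref{le:finite}(iii) for $P_n$ and $P_{n+1}$.
If $y\notin O_n$, the set in question is a single point, by Lemma
\ref{le:finite}(i).

For $y\in O_n$, let $\sigma^\pm(y)$ be the element of $\Sigma_n^\pm$ mapped to
$y$, and let $\rho^\pm(y)$ be the value of the corresponding solution at
$(x_n,0)$. The functions $\rho^\pm$ are continuous. Since
$\Sigma_n^+\cap\Sigma_n^-=\Sigma_{n-1}$, we have $\sigma^+(y)\ne\sigma^-(y)$, and
\eqref{sign} gives $\rho^+(y)\ne\rho^-(y)$. Thus the set
\[
  Q:=\{(y,\rho):\ y\in O_n,\ \rho\text{ lies strictly between }
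  \rho^-(y)\text{ and }\rho^+(y)\}
\]
is connected, and it is disjoint from $P_{n+1}(\Sigma_n)$. If
$g\in K\setminus\Sigma_n$ and $y=P_ng$, then by \eqref{sign} the two numbers
$\rho^\pm(y)-u^g(x_n,0)$ have opposite signs. Hence $O_{n+1}\subset Q$, and so
$O_{n+1}=Q\cap P_{n+1}(K)$. By Lemma \ref{le:finite}, this nonempty set is open,
and it is closed in $Q$ because $P_{n+1}(K)$ is compact. Therefore $O_{n+1}=Q$,
which proves the lemma.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}

\begin{proposition}\label{pr:int}
Let $P$ be an observation of degree $n$ and let $V\in\cE$. Each of the sets
$\cB_n^+$, $\cB_n^-$ contains exactly one solution $U$ with $PU=PV$.
\end{proposition}

\begin{proof}
For each sufficiently negative $r$, Lemma \ref{le:finite}(ii) applied to
$V(\cdot,r)\in K$ gives $\sigma_r\in\Sigma_n^\pm$ with $P\sigma_r=PV$. By Lemma
\ref{le:steps}, a limit of the corresponding solutions along a sequence
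$r\to-\infty$ has the required properties. If $U,\tilde U\in\cB_n^\pm$, then
$U-\tilde U\in\cC_n^+\cap\cC_n^-$ at all times. Uniqueness now follows from
\eqref{both} and (P).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Statement (i) is trivial for $n=0$, and follows from Proposition \ref{pr:int} for
$n\ge1$. If $W\in\cE_n(V)$ and $W\neq U_n^\pm$, then \eqref{sign} gives
\[
  \sgn\big(U_n^\pm(x_n,0)-W(x_n,0)\big)=\pm\prod_{j<n}\sgn(x_n-x_j).
\]
So $W(x_n,0)$ lies between the values $U_n^\pm(x_n,0)$, and these values are taken
only by $U_n^\pm$. Let $\rho$ lie between them. For each $r<0$, the interval in
Lemma \ref{le:slice} contains both values, since $U_n^\pm(\cdot,r)\in K$. Hence
there is a solution with initial time $r$ which equals $V$ at $(x_j,0)$, $j<n$,
and equals $\rho$ at $(x_n,0)$. Letting $r\to-\infty$, we obtain (ii).

If the interval is a point, then $V=U_n^+=U_n^-$ by (ii), and $\ord V<n$ by
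\eqref{both} and Lemma \ref{le:cones}. Conversely, if $\ord V<n$, then
$\cE_n(V)=\{V\}$ by the definition of the order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The points $x_j$ accumulate. By Lemma \ref{le:zero}, the map
$V\mapsto(V(x_j,0))_{j\ge0}$ is therefore injective on $\cE$. By compactness, it
is a homeomorphism onto its image. For the same reason, a sequence belongs to the
image if each of its initial segments is realized by some element of $\cE$.

By Theorem \ref{thm:1}(i) and the compactness of $\cB_n^\pm$, the solutions
$U_n^\pm$ depend continuously on $(V(x_j,0))_{j<n}$. By Theorem \ref{thm:1}(ii),
the recursion \eqref{schur} produces from any $\gamma$ a sequence all of whose
initial segments are realized. Each term of this sequence depends continuously on
$\gamma$. Thus $\Gamma$ is well defined and continuous, and it is onto, again by
(ii). By (iii), relation \eqref{schur} determines $\gamma_n$ from $V$ if
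$n\le\ord V$, and holds for every $\gamma_n$ if $n>\ord V$. This describes the
fibers of $\Gamma$.

Finally, suppose that $V_k\to V$, $W_k\to W$ in $\cE$, and that $W_k=V_k$ at
$(x_j,0)$ for $j<n_k$, where $n_k\to\infty$. Then $W=V$ by injectivity. By
compactness, this proves the uniform convergence $U_n^\pm\to V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By compactness, there is $T$ such that every translate as in the corollary is
within $\e/2$ of some $V\in\cE$ on $[-R,R]^2$. By Theorem \ref{thm:2}, there is
$n$ such that every $V\in\cE$ is within $\e/2$ of $U_n^+$ on this square.
\end{proof}

\section{Solutions of finite order originate from waves}\label{sec:res}

Throughout this section we assume (ND), and we fix $U\in\cE$ with the following
property.
\begin{description}
\item[(Z)] For all $\alpha,\beta\in\R$, and for each nonconstant periodic steady
state $\psi\in\cE$, the numbers of sign changes of $\alpha U_t+\beta U_x$ and
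$U-\psi$ are bounded functions of $t$.
\end{description}
Solutions of finite order satisfy (Z), because $\alpha U_t+\beta U_x$ is the limit
of the quotients $h^{-1}(U(\cdot+\beta h,\cdot+\alpha h)-U)$. So Theorem
\ref{thm:3} follows from Theorem \ref{thm:2} and the next result.

\begin{proposition}\label{pr:res}
If $U$ satisfies {\rm(Z)}, it originates from finitely many waves.
\end{proposition}

\subsection{Spatial trajectories in $A(U)$}
By (Z), the number of intervals of monotonicity of $U(\cdot,t)$ is bounded. So is,
therefore, the number of sign changes of $U-b$ for any zero $b$ of $f$. Lemma
\ref{le:limit} shows that, for $V\in A(U)$, each of the functions
\begin{equation}\label{simple}
  \alpha V_t+\beta V_x,\qquad V-b,\qquad V-\psi
\end{equation}
has a bounded number of sign changes, and either vanishes identically or has only
simple zeros. (For $V-\psi$, pass to a subsequence along which $y_k$ converges
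modulo the period of $\psi$, and apply the lemma to the difference of $U$ and a
fixed translate of $\psi$.)

It follows that $\tau(V(\cdot,t))$ lies in the exterior of every periodic orbit
$\tau(\psi)$. Indeed, $V$ is not a translate of $\psi$, since two distinct
translates cross infinitely often. If the two curves met, the difference of $V$
and a translate of $\psi$ would have a multiple zero. If $\tau(V(\cdot,t))$ were
inside $\tau(\psi)$, then $V-\psi$ would change sign infinitely often.

\begin{lemma}\label{le:crit}
Let $V\in A(U)$.
\begin{itemize}
\item[(i)] If $V$ is independent of $x$, it is a stable zero of $f$. The limits
$U(\pm\infty,t)$ and $V(\pm\infty,t)$ are stable zeros independent of $t$, and
they are approached locally uniformly in $t$.
\item[(ii)] Suppose that $V$ is nonconstant and that $V_x=0$, $V=s$ at some point.
Then $V_{xx}\ne0$ there and $f(s)\ne0$. If $f(s)>0$, then $F\le F(s)$ on $[-1,s]$.
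If $f(s)<0$, then $F\le F(s)$ on $[s,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) An unstable zero is surrounded by periodic orbits, so it does not belong to
$A(U)$. A nonstationary solution of $\dot\zeta=f(\zeta)$ in $[-1,1]$ tends to an
unstable zero as $t\to-\infty$. This proves the first assertion. The limits at
$x=\pm\infty$ exist by monotonicity. They are locally uniform in $t$ because the
time derivatives are bounded, and they solve $\dot\zeta=f(\zeta)$. Their limits as
$t\to-\infty$ belong to $A(U)$, so the same reasoning applies to them.

(ii) The first assertions follow from \eqref{simple} and (i). Suppose that
$f(s)>0$ and $F(s')>F(s)$ for some $s'<s$. Take $s''>s$ so close to $s$ that $f>0$
on $[s,s'']$, $F(s'')<F(s')$, and $F(s'')$ is not a critical value of $F$. The
orbit through $(s'',0)$ is then periodic and surrounds $(s,0)$, which is
impossible. The case $f(s)<0$ is symmetric.
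\end{proof}

For $V\in\cE$ we introduce the Wronskian
\[
  J_V:=V_xV_{xt}-V_tV_{xx}.
\]
It is the Jacobian of the map $(x,t)\mapsto(V,V_x)$. Along a curve $x=\xi(t)$ on
which $V$ is constant and $V_x\neq0$, we have
\begin{equation}\label{level}
  \frac{d}{dt}V_x(\xi(t),t)=\frac{J_V}{V_x}.
\end{equation}
The sign of $J_V$ is unchanged under the symmetries $x\mapsto-x$ and
$(V,f)\mapsto(-V,-f(-\,\cdot))$, which we use below without further comment.

\begin{lemma}\label{le:J0}
If $V\in A(U)$ and $J_V$ vanishes at one point, then $V$ is a stable zero or a
wave.
\end{lemma}

\begin{proof}
Some combination $\alpha V_t+\beta V_x$ with $(\alpha,\beta)\neq(0,0)$ has a
multiple zero, and hence vanishes identically. If $V$ is not a stable zero, then
$V=\phi(x-ct)$ with $\phi$ nonconstant, and $\phi(\pm\infty)$ are stable zeros. If
$\phi'$ has no zeros, $V$ is a front.

Suppose that $\phi'(y)=0$, $\phi(y)=s$, and, say, $f(s)>0$. Then $y$ is a strict
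local maximum point, and $F\le F(s)$ on $[-1,s]$. If $c\ne0$, then by \eqref{H}
the quantity $\frac12\phi'^2+F(\phi)$ increases strictly from the value $F(s)$ as
we move away from $y$ in one of the two directions. In that direction $\phi$
decreases, with $|\phi'|$ eventually bounded away from zero. This is impossible.
So $c=0$, $\phi$ is symmetric about $y$, and $V$ is a ground state.
\end{proof}

\subsection{The sign of the Wronskian}

\begin{lemma}\label{le:Jpos}
If $V\in A(U)$ is neither a stable zero nor a wave, then $J_V>0$ everywhere.
\end{lemma}

\begin{proof}
By Lemma \ref{le:J0}, it suffices to rule out that $J_V<0$ everywhere. Assume that
this holds.

\emph{Case 1: $V_x$ has no zeros.} Say $V_x>0$, with limits $a<b$ at $\mp\infty$.
For $s\in(a,b)$, let $p(s,t)$ be the value of $V_x(\cdot,t)$ at the point where
$V(\cdot,t)=s$. By \eqref{level}, $p$ is strictly decreasing in $t$. Put
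$p_*(s):=\lim_{t\to-\infty}p(s,t)$. Let $W\in A(U)$ be a limit of
$V(\cdot+y_k,\cdot+t_k)$, where $t_k\to-\infty$ and $V(y_k,t_k)=(a+b)/2$. Then
$a<W<b$ and $W_x\ge p(W,0)>0$. Hence $W(\cdot,t)$ increases from $a$ to $b$, and
$W_x=p_*(W)$. By \eqref{level}, $J_W=0$, so $W$ is a front. By Theorem
\ref{thm:FM} and parabolic estimates, $p(s,t)\to p_*(s)$ also as $t\to\infty$.
This contradicts the strict monotonicity.

\emph{Case 2: $V_x(y_0,t_0)=0$ at some point.} Put $s_0:=V(y_0,t_0)$, and say
$f(s_0)>0$. Let $\beta<s_0<b$ be the adjacent zeros of $f$; thus $\beta$ is
unstable and $b$ is stable. Continue the nondegenerate critical point backward in
time to a curve $\xi(t)$, on the maximal interval $(t_*,t_0]$ on which
$M(t):=V(\xi(t),t)\in(\beta,b)$. On this curve $M'=V_t$ and $J_V=-V_tV_{xx}$, so
$M'$ has the sign of $V_{xx}$.

Since $\beta$ is a strict local minimum point of $F$, Lemma \ref{le:crit}(ii)
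shows that $M$ stays away from $\beta$. By that lemma and the compactness of
$A(U)$, $|V_{xx}|$ is bounded away from zero at critical points whose values lie
in a compact subset of $(\beta,b)$. Therefore, if $M$ stays away from $b$, then
$\xi'=-V_{xt}/V_{xx}$ is bounded and $t_*=-\infty$.

Suppose that the critical point is a local minimum. Then $M\le s_0$, so
$t_*=-\infty$, and $M'\ge f(M)$ is bounded below by a positive constant on
$(-\infty,t_0]$. This is absurd. Thus all critical points of $V$ with $f(V)>0$ are
local maxima. By symmetry, those with $f(V)<0$ are local minima. If there were two
adjacent critical points, their values $s'<s$ would satisfy $f(s')<0<f(s)$. Lemma
\ref{le:crit}(ii) would give $F(s')=F(s)=\max_{[-1,s]}F$, contradicting
$F'(s')<0$. So $\xi(t)$ is the only critical point of $V(\cdot,t)$, and
$M(t)=\max V(\cdot,t)$ is strictly decreasing.

Let $M_*:=\lim_{t\searrow t_*}M(t)\in(s_0,b]$. Lemma \ref{le:crit}(ii), applied at
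$s_0$, gives
\begin{equation}\label{record}
  F(s')<F(s)\qquad(s_0<s\le b,\ -1\le s'<s).
\end{equation}
If $M_*<b$, then $t_*=-\infty$, and $M'(t_k)\to0$ for some $t_k\to-\infty$. A
limit $W\in A(U)$ of $V(\cdot+\xi(t_k),\cdot+t_k)$ satisfies $W=M_*$ and
$W_x=W_t=0$ at the origin. By Lemma \ref{le:J0}, $W$ is a ground state with
maximum $M_*$. Then $F(W(\infty))=F(M_*)$, contradicting \eqref{record}.

If $M_*=b$, then $V(\cdot+\xi(t),t)\to b$ locally uniformly as $t\searrow t_*$, by
Lemma \ref{le:crit}(ii). Take $s\in(s_0,b)$. By \eqref{record}, the solution of
$\varphi''+f(\varphi)=0$ with $\varphi(0)=s$, $\varphi'(0)=0$ descends to $-1$ at
the ends of a bounded interval $[-\ell,\ell]$. For $t$ close to $t_*$, we have
$V(\cdot+\xi(t),t)\ge\varphi$ on this interval. The comparison principle gives
$\max V(\cdot,t_0)\ge s>s_0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pr:res}}
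\emph{Step 1: $A(U)$ consists of stable zeros and waves.} Suppose that $V\in A(U)$
is neither. By Lemma \ref{le:Jpos}, the map $(V,V_x)$ is a local diffeomorphism,
so its image is open. There are only finitely many trajectories of waves. We can
thus choose a point $(s,p)$ of the image which lies on none of them, with
$f(s)\ne0$ and, say, $p>0$. By Lemma \ref{le:Jpos} and compactness, there is $t_1$
such that
\begin{equation}\label{outward}
  J_U(x,t)>0\quad\text{whenever }t\le t_1\text{ and }(U,U_x)(x,t)=(s,p).
\end{equation}
The map $(V,V_x)$ is a limit in $C^1_{loc}$ of translates of $(U,U_x)$. Hence
$(U,U_x)$ takes the value $(s,p)$ at a sequence of times tending to $-\infty$.

Let $N(t)$ be the number of points $x$ with $U(x,t)=s$ and $U_x(x,t)>p$. It is
bounded by (Z). Since $s\ne U(\pm\infty,t)$, the points where $U=s$ stay in a
bounded set, locally in $t$. Those with $U_x\ge p$ move along $C^1$ curves, on
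which $U_x$ can cross the value $p$ only upward, by \eqref{level} and
\eqref{outward}. So $N$ is nondecreasing on $(-\infty,t_1]$, and it jumps at each
time when $(U,U_x)$ takes the value $(s,p)$. This contradicts its boundedness.

\emph{Step 2: the decomposition.} Let $\beta$ be an unstable zero. By Lemmas
\ref{le:zero} and \ref{le:crit}(i), for all sufficiently negative $t$ the zeros of
$U(\cdot,t)-\beta$ are simple and lie on finitely many $C^1$ curves. Let
$\xi_1(t)<\dots<\xi_l(t)$ be all these curves, for all unstable zeros.

Each wave takes any given value at most twice. By Step 1, the set of limit points
of $U(\cdot+\xi_j(t),\cdot+t)$ as $t\to-\infty$ is therefore finite. It is also
connected, so it consists of a single wave, and $\xi_j'=-U_t/U_x$ converges to the
speed of this wave. Similarly, $\xi_{j+1}-\xi_j$ has only finitely many limit
points, so it has a limit in $(0,\infty]$. Divide the $\xi_j$ into maximal groups
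at bounded mutual distances. Let $a_i$ be the first member of the $i$th group, and
let $\phi_i$ be the corresponding wave.

Every wave crosses an unstable zero. Hence, along any sequence of points whose
distance from all the $a_i(t)$ tends to infinity as $t\to-\infty$, all limit
points of $U$ are stable zeros. Between two consecutive groups, and outside all
the groups, $U$ does not meet any unstable zero, so only one stable zero is
possible in each of these regions. It must be the limit of the adjacent waves.
This proves \eqref{orig}. \qed

\section{The bistable case}\label{sec:bi}

In this section we assume (B).

\subsection{Solutions with finitely many layers}

\begin{lemma}\label{le:c}
Condition {\rm(c)} of Theorem \ref{thm:4} implies {\rm(Z)}.
\end{lemma}

\begin{proof}
Since numbers of sign changes do not increase, it suffices to bound them for
sufficiently negative $t$. Choose $\kappa,\e>0$ such that $f'(s)\le-\kappa$ for
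$|s|>1-\e$. Let $S_t:=\{x:|U(x,t)|\le1-\e\}$. By (c), there are $m$ and $t_0$ such
that $|S_t|\le m$ for $t\le t_0$. Also $f'(U)\le-\kappa+\Lambda\mathbf1_{S_t}$,
where now $\Lambda:=\kappa+\max f'$.

Let $w=\alpha U_t+\beta U_x$. Then
$|w|_t\le|w|_{xx}-\kappa|w|+\Lambda\|w\|_\infty\mathbf1_{S_t}$. Duhamel's formula,
started at $-\infty$, shows that $w(\cdot,t)$ is bounded in $L^1(\R)$ for
$t\le t_0$. Hence $\|w(\cdot,t)\|_{L^2}\le C$ for these $t$.

Suppose that $w(\cdot,t_1)$, where $t_1\le t_0$, has alternating signs at $N$
points. Let $\Omega_1,\dots,\Omega_N$ be the components of
$\{w\neq0\}\cap\{t\le t_1\}$ containing these points. They are distinct: otherwise
one of them would enclose a bounded component, contrary to the maximum principle.
Put $w_j:=w\mathbf1_{\Omega_j}$, and let $m_j(t)$ be the measure of
$\{x\in S_t:(x,t)\in\Omega_j\}$. Testing the equation with $w_j$ and using
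$\|g\|_\infty^2\le\|g\|_{L^2}\|g'\|_{L^2}$, we get
\begin{align*}
  \frac12\frac d{dt}\|w_j\|_{L^2}^2
  &\le-\|\partial_xw_j\|_{L^2}^2-\kappa\|w_j\|_{L^2}^2
  +\Lambda m_j\|w_j\|_\infty^2\\
  &\le\Big(\frac{\Lambda^2m_j^2}4-\kappa\Big)\|w_j\|_{L^2}^2 .
\end{align*}
Since $\sum m_j\le m$, it follows that, for all $t<t_1$,
\[
  0<\prod_{j=1}^N\|w_j(\cdot,t_1)\|_{L^2}\le
  C^N\exp\big((t_1-t)(\Lambda^2m^2/4-N\kappa)\big).
\]
Hence $N\le\Lambda^2m^2/(4\kappa)$.

Now let $\psi$ be a nonconstant periodic steady state, so $\max|\psi|<1$. By (c)
and the bound on $U_x$, for sufficiently negative $t$ the zeros of
$U(\cdot,t)-\psi$ are covered by a bounded number of unit intervals. Suppose that
the number of zeros in $[y_k,y_k+1]$ at times $t_k\to-\infty$ tends to infinity. A
subsequence of $(U-\psi)(\cdot+y_k,\cdot+t_k)$ converges to a solution $\tilde w$
of a linear equation, and $\tilde w\not\equiv0$ by (c). Choose a bounded open
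interval $I\supset[0,1]$ and $s<0$ such that $\tilde w\ne0$ on
$\partial I\times[s,0]$ and $\tilde w(\cdot,s)$ has only simple zeros in $I$. By
Lemma \ref{le:zero}, for large $k$ the number of zeros in question is at most
$z_I(\tilde w(\cdot,s))$, a contradiction.
\end{proof}

\subsection{Superpositions of waves are extremal}
We identify a wave $\phi$ with the solution $\phi(x-ct)$, and denote by
$\nu(\phi)$ the sign of $\phi(\infty)$. We first treat a single wave.

\begin{lemma}\label{le:one}
Let $\phi$ be a wave, $m=m(\phi)$, and $\nu=\nu(\phi)$. Then $\phi\in\cB_m^\nu$.
Moreover, if $\Psi\in\cB_m^\nu$ satisfies one of the following conditions, then
$\Psi=\phi$:
\begin{itemize}
\item[(i)] at some time, $\Psi=\theta$ at all zeros of $\phi-\theta$;
\item[(ii)] $\|(\Psi-\phi)(\cdot,t)\|_\infty\to0$ as $t\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
A front belongs to $\cB_1^\nu$ by Theorem \ref{thm:FM}, applied to the initial
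value $\nu\sgn x$, and Lemma \ref{le:steps}. Let $\phi$ be a ground state, say with
limits $-1$. Then $F(1)>F(-1)$, and all ground states are translates of $\phi$. By
Theorem \ref{thm:1} with $V\equiv\theta$, there is $W\in\cB_2^-$ which equals
$\theta$ at two points at time $0$. The constant $\theta$ has infinite order,
because there are periodic steady states around it. So $W\neq\theta$, and for
$t\le0$ the signs of $W-\theta$ are $-,+,-$. By Theorem \ref{thm:3}, $W$
originates either from $\phi$, or from an increasing front followed by a
decreasing one. In the latter case \eqref{H} gives $c_1<0<c_2$, which is
impossible. Hence $\phi\in A(W)\subset\cB_2^-$.

Under (i), $\Psi=\phi$ by the uniqueness in Proposition \ref{pr:int}. Assume (ii).
If $\phi$ is a front, then $\Psi$ takes the value $\theta$. By (i) it is a
translate of $\phi$, and so it equals $\phi$.

Let $\phi$ be a ground state, which we may take to be even. For large $t$, the
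function $\Psi(\cdot,t)-\theta$ has two zeros. Reflection about their midpoint
preserves $\cB_2^\nu$, so by uniqueness $\Psi$ is symmetric about this point, at
all times. By (ii), this point is $0$. Thus $\Psi-\phi$ is even. By \eqref{both}
it has at most one sign change, and hence it has none. If $\Psi\neq\phi$, then
$y(t):=\int|\Psi-\phi|\chi\,dx$ is positive and satisfies
$y'=(\lambda+o(1))y$ as $t\to\infty$. This contradicts (ii).
\end{proof}

For the rest of this subsection, let $U$ originate from the waves
$\phi_1,\dots,\phi_k$, $k\ge1$. Put $m_i:=m(\phi_i)$, $n:=\sum m_i$, and
$\nu:=\nu(\phi_k)$. The set $A(U)$ consists of translates of the $\phi_i$ and of
stable zeros. For all sufficiently negative $t$, the function $U(\cdot,t)-\theta$
has exactly $n$ zeros $\xi_1(t)<\dots<\xi_n(t)$, which depend continuously on $t$.
The next lemma says that perturbations of $U$ which vanish at these zeros at the
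final time decay exponentially.

\begin{lemma}\label{le:decay}
There are $t_0\in\R$, $\eta_0>0$, and $C_0\ge1$ with the following property. Let
$t_1\le t_2\le t_0$, and let $w$ solve \eqref{lin} on $\R\times[t_1,t_2]$, with
$|q-f'(U)|\le\eta_0$. If $w(\xi_j(t_2),t_2)=0$ for $j=1,\dots,n$, then
\[
  \|w(\cdot,t)\|_\infty\le C_0e^{-\delta(t-t_1)}\|w(\cdot,t_1)\|_\infty
  \qquad(t_1\le t\le t_2).
\]
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples (we omit the index) with
$t_2\to-\infty$, $\|q-f'(U)\|_\infty\to0$, $\|w(\cdot,t_1)\|_\infty=1$, and
\[
  N:=\sup_{\R\times[t_1,t_2]}e^{\delta(t-t_1)}|w(x,t)|\to\infty .
\]
Choose $(y,s)$ at which this weighted modulus is at least $N/2$. Since $q$ is
bounded, $s-t_1\to\infty$. Extend $w$ to $t>t_2$ using $q=f'(U)$, and consider
$N^{-1}e^{\delta(s-t_1)}w(\cdot+y,\cdot+s)$. Along a subsequence,
$t_2-s\to\vartheta\in[0,\infty]$, the translates $U(\cdot+y,\cdot+s)$ converge to
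some $\phi\in A(U)$, and the rescaled functions converge to a solution $W$ of the
equation linearized at $\phi$. We have $|W(0,0)|\ge1/2$ and
$\|W(\cdot,t)\|_\infty\le e^{-\delta t}$ for $t<\vartheta$.

In the frame moving with $\phi$, we have $W_t=L_\phi W$. For any $t'<t<\vartheta$,
the stable component of $W(\cdot,t)$ is bounded by
$Ce^{-2\delta(t-t')}e^{-\delta t'}$. Letting $t'\to-\infty$, we see that it is
zero. So $\phi$ is a wave and
\[
  W=\alpha\phi'+\beta e^{\lambda t}\chi,
\]
where the second term is present only for a ground state. If $\vartheta=\infty$,
the decay of $W$ gives $\alpha=\beta=0$. If $\vartheta<\infty$, then
$W(\cdot,\vartheta)$ vanishes at the zeros of $\phi-\theta$. At these zeros
$\phi'\ne0$. For a ground state, $\phi'$ has opposite signs at the two zeros,
while $\chi>0$. So again $\alpha=\beta=0$, contradicting $W(0,0)\ne0$.
\end{proof}

\begin{proposition}\label{pr:shadow}
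Under the above assumptions, $U\in\cB_n^\nu$.
\end{proposition}

\begin{proof}
For $r<T\le t_0$, let $u^{r,T}$ be the solution with initial value in
$\Sigma_n^\nu$ at time $r$ which equals $\theta$ at the $n$ points $(\xi_j(T),T)$.
It exists and is unique by Lemma \ref{le:finite}(ii). Its initial value has
exactly $n$ jumps, by Lemma \ref{le:finite}(i) with $g\equiv\theta$. By uniqueness
and the compactness of $\Sigma_n^\nu$, the jumps depend continuously on $T$. By
\eqref{dep}, so does $u^{r,T}$, in the supremum norm on $\R\times[r+1,t_0]$.

Set $w^{r,T}:=u^{r,T}-U$. Choose $\eta\in(0,1)$ so small that
$|f'(s)-f'(s')|\le\eta_0$ for $|s-s'|\le\eta$, and that $g-\theta$ has at least
$m(\phi)$ sign changes whenever $\phi$ is a wave and $\|g-\phi\|_\infty\le\eta$.
We claim that there is $L\ge1$ such that, for all sufficiently negative $r$,
\begin{equation}\label{claim}
  d(T):=\sup_{r+L\le t\le T}\|w^{r,T}(\cdot,t)\|_\infty<\eta
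  \qquad(r+L\le T\le t_0).
\end{equation}
Once this is proved, Lemma \ref{le:decay} gives
$\|w^{r,t_0}(\cdot,t)\|_\infty\le C_0e^{-\delta(t-r-L)}$ for $r+L\le t\le t_0$.
Hence $u^{r,t_0}\to U$ as $r\to-\infty$, and Lemma \ref{le:steps} yields the
conclusion.

Suppose that the claim fails for every $L$.

\emph{Step 1: the limit $r\to-\infty$ for fixed $L$.} There is a sequence
$r\to-\infty$ along which \eqref{claim} fails. For each such $r$, let $T$ be the
least time with $d(T)\ge\eta$. By continuity, either $T=r+L$ or $d(T)=\eta$. In
both cases, using Lemma \ref{le:decay} in the second, we have
\begin{equation}\label{two}
\begin{gathered}
  \|w^{r,T}(\cdot,r+L)\|_\infty\ge\eta/C_0,\\
  \|w^{r,T}(\cdot,t)\|_\infty\le2C_0e^{-\delta(t-r-L)}\quad(r+L\le t\le T).
\end{gathered}
\end{equation}
For each $i$, move the origin to the point $(a_i(r+L),r+L)$. The translates of $U$
converge to $\phi_i$. Along a subsequence, $T-r-L\to\vartheta_L\in[0,\infty]$, and
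the translates of $u^{r,T}$ converge to a solution $\Psi_i^L$ with step initial
value at time $-L$.

The function $\Psi_i^L(\cdot,0)-\theta$ has at least $m_i$ zeros. This follows
from the interpolation conditions if $T=r+L$, and from the choice of $\eta$ if
$d(T)=\eta$. So the initial value of $\Psi_i^L$ has at least $m_i$ jumps. Now the
$a_i$ move apart, and only $n=\sum m_i$ jumps are available. Hence exactly $m_i$
jumps stay at bounded distance from $a_i$, and there are no others. Counting them
from the right, we see that between these groups of jumps, and outside them, the
initial values of $u^{r,T}$ equal the corresponding constants $b_i$ in
\eqref{orig}. Therefore $\Psi_i^L(\cdot,-L)\in\Sigma_{m_i}^{\nu(\phi_i)}$.
Moreover, $w^{r,T}(\cdot,r+L)\to0$ along any sequence of points whose distance
from all the $a_i(r+L)$ tends to infinity. By \eqref{two}, there is thus an index
$i$ with
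\begin{equation}\label{far}
  \|\Psi_i^L(\cdot,0)-\phi_i\|_\infty\ge\eta/C_0 .
\end{equation}
Also, $\|(\Psi_i^L-\phi_i)(\cdot,t)\|_\infty\le2C_0e^{-\delta t}$ for
$0\le t<\vartheta_L$. If $\vartheta_L<\infty$, then at time $\vartheta_L$ we have
$\Psi_i^L=\theta$ at all zeros of $\phi_i-\theta$.

\emph{Step 2: the limit $L\to\infty$.} Along a sequence $L\to\infty$, the index
$i$ is fixed, $\vartheta_L\to\vartheta\in[0,\infty]$, and $\Psi_i^L\to\Psi$
locally uniformly. By Lemma \ref{le:steps}, $\Psi\in\cB_{m_i}^{\nu(\phi_i)}$. The
limit satisfies condition (i) of Lemma \ref{le:one} if $\vartheta<\infty$, and
condition (ii) if $\vartheta=\infty$. Hence $\Psi=\phi_i$.

By \eqref{both} and Lemma \ref{le:cones}, the differences
$\Psi_i^L(\cdot+h,0)-\Psi_i^L(\cdot,0)$ have at most $m_i-1$ sign changes, and
hence so does $\partial_x\Psi_i^L(\cdot,0)$. The function $\phi_i'$ has exactly
$m_i-1$ sign changes. So, for large $L$, outside a fixed bounded interval
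$\Psi_i^L(\cdot,0)$ is monotone in the same direction as $\phi_i$. Since
$|\Psi_i^L|\le1=|\phi_i(\pm\infty)|$, the convergence
$\Psi_i^L(\cdot,0)\to\phi_i$ is uniform on $\R$. This contradicts \eqref{far}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:4} and \ref{thm:5}}

\begin{proof}[Proof of Theorem \ref{thm:4}]
(i) Theorem \ref{thm:3} shows that (a) implies (b). Clearly (b) implies (c), and
(c) implies (b) by Lemma \ref{le:c} and Proposition \ref{pr:res}. Assume (b). If
$k=0$, then $U$ tends uniformly to $1$ or $-1$ as $t\to-\infty$. By stability, $U$
equals this constant and belongs to $\cB_0^\pm$. If $k\ge1$, Proposition
\ref{pr:shadow} gives $U\in\cB_n^\nu$. Thus $\ord U\le n$, and equality holds
because $\theta\in\cE$. By Lemma \ref{le:crit}(i),
$U(\infty,t)=\phi_k(\infty)$ for all $t$.

(ii) Let $V=\Gamma(\gamma)$. If $|\gamma_n|=1$, then $V=U_n^\pm$ by Theorem
\ref{thm:1}(ii), so $\ord V\le n$. Conversely, let $\ord V=n<\infty$. By (i), $V$
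equals $U_n^+$ or $U_n^-$. These two solutions differ at $(x_n,0)$, by Theorem
\ref{thm:1}(iii), so $\gamma_n=\pm1$. On the set of solutions of order $n$, the
parameters $\gamma_0,\dots,\gamma_n$ depend continuously on $V$, by \eqref{schur}.
This set is therefore homeomorphic to $(-1,1)^n\times\{-1,1\}$.

(iii) By (ii) and Theorem \ref{thm:2}, $\cE$ is the quotient of $[-1,1]^{\N_0}$ in
which two sequences are identified if they agree up to and including their first
term of modulus one. Let $\mathcal S$ be the set of holomorphic functions in the
unit disc which are bounded by $1$ and have real Taylor coefficients. Schur's
algorithm \cite{Sc} gives a continuous surjection $[-1,1]^{\N_0}\to\mathcal S$
with exactly the same fibers. So $\cE$ is homeomorphic to $\mathcal S$. The map
$\sum g_jz^j\mapsto(2^{-j}g_j)_j$ identifies $\mathcal S$ with an
infinite-dimensional compact convex subset of $\ell^2$. By Keller's theorem
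\cite{Ke}, every such set is homeomorphic to the Hilbert cube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:5}]
Since $f$ is smooth, a nontrivial difference $w$ of two solutions solves
\eqref{lin} with smooth $q$. Suppose that $w(\cdot,t_0)$ vanishes to order $\mu$
at $x_0$. The leading term of the parabolic Taylor expansion of $w$ at $(x_0,t_0)$
is a multiple of the heat polynomial of degree $\mu$. Consequently \cite{An}, near
$x_0$ the function $w(\cdot,t)$ has exactly $\mu$ sign changes for $t$ slightly
less than $t_0$, and exactly $\mu-2\lfloor\mu/2\rfloor$ for $t$ slightly greater.

Let $D$ be a configuration of degree $n\ge1$. Let $P_Du$ consist of the numbers
$\partial_x^ju(x,t)$ with $0\le j<D(x,t)$. Suppose that $P_Dw=0$. Just before time
$0$, the function $w$ has at least $\sum_xD(x,0)$ sign changes. At each earlier
time $t$ it loses at least $\sum_xD(x,t)$ of them, unless their number is
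infinite, because the values $D(x,t)$ are even. So $P_D$ is an observation of
degree $n$.

Let $U$ have finite order $n$. On bounded time intervals, the zeros of $U-\theta$
stay in a bounded set, by Lemma \ref{le:crit}(i). They are therefore lost only at
multiple zeros, and the above count is exact:
\[
  \deg D_U=\lim_{t\to-\infty}z(U(\cdot,t)-\theta)=n .
\]
Two such solutions with the same configuration $D$ and the same limit at
$x=\infty$ belong to the same set $\cB_n^\pm$, by Theorem \ref{thm:4}(i). If
$n\ge1$, they both satisfy $P_DU=P_D\theta$, so they coincide by Proposition
\ref{pr:int}. The case $n=0$ corresponds to the constants $\pm1$.

Conversely, let $D$ have degree $n\ge1$. By Proposition \ref{pr:int} with
$V\equiv\theta$, there is $U\in\cB_n^\pm$ with $P_DU=P_D\theta$. As $\theta$ has
infinite order, $U\ne\theta$. Now $D_U\ge D$ and $\deg D_U=\ord U\le n$, so
$D_U=D$. For sufficiently negative $t$, the function $U(\cdot,t)-\theta$ belongs
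to $\cC_n^\pm$ and has exactly $n$ sign changes. Hence $U(\infty,t)=\pm1$.
\end{proof}

\end{document}
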